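\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\EH}{Erd\H{o}s-Hajnal}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\medskip}

\title{Erd\H{o}s-Hajnal for graphs with a forbidden chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph $H$ has the \EH{} property if all graphs with no induced copy of $H$ have cliques or stable sets of polynomial size. This was recently proved for paths. We prove it for every {\em chain}: a graph whose vertices can be listed so that each is adjacent to its predecessor and to no other earlier vertex, or to all earlier vertices except its predecessor.

We also show that the property survives attaching a pendant path at certain vertices. In particular, it holds for every tree obtained from a path by adding one leaf, in any position.
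\end{abstract}

\section{Introduction}

Every $n$-vertex graph has a clique or stable set of size $\Omega(\log n)$~\cite{ESz}, and random graphs show that no more can be guaranteed~\cite{E}. Erd\H{o}s and Hajnal~\cite{EH} proposed that forbidding a single induced subgraph raises this bound to a power of $n$. A graph is {\em $H$-free} if it has no induced subgraph isomorphic to $H$. We say $H$ has the {\em \EH{} property} if, for some $\tau>0$, every non-null $H$-free graph $G$ has a clique or stable set with at least $|G|^\tau$ vertices.

\begin{thm}\label{conj}
{\bf Conjecture:} Every graph has the \EH{} property.
\end{thm}

The property passes to complements and to induced subgraphs. To {\em substitute} $H_2$ for a vertex $v$ of $H_1$ is to replace $v$ by a copy of $H_2$, all of whose vertices inherit the neighbours of $v$. Alon, Pach and Solymosi~\cite{aps} proved:

\begin{thm}\label{aps}
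If $H_1,H_2$ have the \EH{} property, then so does every graph obtained by substituting $H_2$ for a vertex of $H_1$.
\end{thm}

Attention therefore centres on {\em prime} graphs, those not obtainable from smaller graphs by substitution. The conjecture was proved for the bull by Chudnovsky and Safra~\cite{safra}, and for the five-cycle by Chudnovsky, Scott, Seymour and Spirkl~\cite{C5}. Nguyen, Scott and Seymour proved it for an infinite family of prime graphs, each having a leaf both in itself and in its complement~\cite{nss4}, and for the five-vertex path~\cite{nss7}. Two six-vertex graphs were added by Huang, Ju and Zhou~\cite{hjz}, and another by Tran and Nguyen~\cite{tn}.

Most recently, Nguyen~\cite{nguyen} and Huang, Zhou and Zhou~\cite{hzz} independently settled all paths; a further proof, by a team at Google, is reported in~\cite{nguyen}. Nguyen went somewhat beyond paths. Let $S_{a,b,c}$ be the tree formed by three paths of lengths $a,b,c$ with a common end $r$. Let $S'_{1,2,c}$ be obtained from $S_{1,2,c}$ by joining the neighbours of $r$ on the paths of lengths one and two. The following is from~\cite{nguyen}, and includes the two graphs of~\cite{hjz}.

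\begin{thm}\label{known}
All paths, and the graphs $S_{1,2,c}$ and $S'_{1,2,c}$ for all $c\ge1$, have the \EH{} property.
\end{thm}

A {\em chain} is a graph whose vertices can be numbered $v_0,\ldots,v_k$ so that for $1\le i\le k$, the vertex $v_{i-1}$ is either the only neighbour or the only non-neighbour of $v_i$ in $\{v_0,\ldots,v_{i-1}\}$. The choice is made separately for each $i$. Chains were studied by Chudnovsky, Kim, Oum and Seymour~\cite{ckos}, as one of the unavoidable types of induced subgraph of large prime graphs. Our first result is:

\begin{thm}\label{chainthm}
Every chain has the \EH{} property.
\end{thm}

This contains all of \ref{known}. Paths come from choosing ``only neighbour'' every time, and $S_{1,2,c}$ and $S'_{1,2,c}$ come from making that choice for every $i\ge2$ except $i=3$. The other sequences of choices give many graphs that, as far as we know, were not previously covered. A small prime example is the complement of the five-vertex path, with a path of length two attached at a vertex of degree three.

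Our second result gives new trees, the smallest being $S_{1,3,3}$:

\begin{thm}\label{clawthm}
$S_{1,b,c}$ has the \EH{} property for all $b,c\ge1$.
\end{thm}

Both are instances of a closure theorem. To {\em attach a pendant path} at a vertex $u$ is to add new vertices $p_1,\ldots,p_\ell$, where $\ell\ge1$, and the edges $up_1,p_1p_2,\ldots,p_{\ell-1}p_\ell$. Let us say a vertex $u$ of a graph $J$ is a {\em hinge} if either
\begin{itemize}
\item[(H1)] $u$ has at most one non-neighbour in $J$; or
\item[(H2)] there is an induced path $u,q_1,\ldots,q_m$ with $m\ge2$, such that every other vertex of $J$ is adjacent to $u$, and is adjacent to all or none of $q_1,\ldots,q_m$.
\end{itemize}

\begin{thm}\label{hingethm}
If $J$ has the \EH{} property, then so does every graph obtained from $J$ by attaching a pendant path at a hinge.
\end{thm}

The case of (H1) with $\ell=1$ follows from~\cite{nss4}. One would like to attach pendant paths at arbitrary vertices, which would give all forests. We have not been able to do this. Our results do not cover $S_{2,2,2}$, or cycles of length at least six.

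We follow the two-stage plan of \cite{nss7,hjz,nguyen,hzz}. The first stage finds many large sets, each pair of which is very sparse or very dense. The second turns them into large sets that are pairwise complete or pairwise anticomplete, using the iterative sparsification of~\cite{nss4}. For paths, Nguyen carries out the first stage with a form of the Gy\'arf\'as path argument~\cite{gyarfas} that runs through blockades, and our argument has that general shape. The new ingredient is a lemma about bipartite graphs, used in place of the comb lemma of~\cite{C5}. It gives many sets, each pair of which is distinguished by outside vertices {\em in both directions}, so it treats the two kinds of step in a chain alike. For the second stage we adapt the ``lifts'' and ``arms'' of~\cite{hzz}. The only results we assume are \ref{aps}, \ref{rodl} and \ref{viral}.

Section 2 proves the bipartite lemma and Section 3 applies it. Sections 4 and 5 prepare the second stage. We prove \ref{chainthm} in Section 6, and \ref{hingethm} and \ref{clawthm} in Section 7.

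Graphs are finite and simple, and $|G|$ is the number of vertices of $G$. A {\em copy} of $H$ in $G$ is an isomorphism from $H$ to an induced subgraph of $G$. Disjoint sets of vertices are {\em complete} if all edges between them are present, and {\em anticomplete} if none are. A vertex is {\em mixed} on a set not containing it if it has both a neighbour and a non-neighbour there. A {\em blockade} is a sequence of disjoint nonempty sets of vertices, its {\em blocks}. Its {\em length} is the number of blocks, and its {\em width} is the size of the smallest. It is {\em complete} or {\em anticomplete} if every two of its blocks are.

\section{A lemma about bipartite graphs}

Let $A,B$ be disjoint sets of vertices of a graph. The {\em $A$-classes} of $B$ are the maximal subsets of $B$ whose members all have the same neighbours in $A$. A blockade in $B$ is {\em $A$-separated} if for every ordered pair $(X,Y)$ of distinct blocks, some vertex of $A$ is complete to $X$ and anticomplete to $Y$.

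\begin{thm}\label{sperner}
Let $A,B$ be disjoint, with $|A|\le s$ and $B\neq\emptyset$, and let $0<\theta\le1$. Suppose that every $A$-class of $B$ has size less than $\theta|B|$. Then there is an $A$-separated blockade in $B$ such that
\begin{itemize}
\item every block has size at least $\theta|B|/(4s)$ and less than $\theta|B|$; and
\item the union of the blocks has size at least $|B|/(4s^2)$.
\end{itemize}
In particular its length is at least $1/(4s^2\theta)$.
\end{thm}
\Proof
Let $A=\{a_1,\ldots,a_n\}$ and $A_i=\{a_1,\ldots,a_i\}$; note that $n\ge 1$. For $1\le i\le n$, a {\em piece of level $i$} is an $A_i$-class of size less than $\theta|B|$ that is included in an $A_{i-1}$-class of size at least $\theta|B|$. The pieces partition $B$. There are at most $2/\theta$ of each level, so the pieces of size less than $\theta|B|/(4s)$ cover at most half of $B$. Discard them.

Give each remaining piece the label $(i,j)$, where $i$ is its level and $j$ is the number of neighbours its vertices have in $A_i$. There are at most $s(s+3)/2\le 2s^2$ labels, so the pieces with some label $(i,j)$ cover at least $|B|/(4s^2)$ vertices. Any two of these pieces have different neighbourhoods in $A_i$, of the same size, so neither neighbourhood includes the other. Hence they form an $A$-separated blockade. This proves \ref{sperner}.\bbox

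We will use \ref{sperner} with $A$ a small random sample, as in the regularity lemmas for bounded VC-dimension~\cite{fps,ls}. For nonempty disjoint $A,C$, let $\delta_A(C)$ be the probability that $a$ is mixed on $\{b,b'\}$, where $a\in A$ and $b,b'\in C$ are uniform and independent. A {\em random block} of a blockade is the block containing a uniformly random vertex of the union of its blocks.

\begin{thm}\label{sample}
Let $A,B$ be disjoint and nonempty, let $\eta,\theta\in(0,1)$, and let $s$ be an integer with $\exp(-\eta s)\le\eta\theta$. Then either
\begin{itemize}
\item there are $A'\subseteq A$ and $B'\subseteq B$ with $|A'|\le s$ and $|B'|\ge|B|/2$, such that every $A'$-class of $B'$ has size less than $\theta|B|$; or
\item there is a blockade in $B$ of width at least $\theta|B|$, covering at least half of $B$, such that for a random block $C$ the expectation of $\delta_A(C)$ is at most $4\eta$.
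\end{itemize}
\end{thm}
\Proof
Call $(b,b')\in B^2$ {\em far} if more than $\eta|A|$ vertices of $A$ are mixed on $\{b,b'\}$. Form $A'$ by making $s$ independent uniform choices from $A$. A far pair lies within an $A'$-class with probability at most $\exp(-\eta s)$. So we may fix $A'$ such that at most $\eta\theta|B|^2$ far pairs lie within $A'$-classes.

If a class $C$ with $|C|\ge\theta|B|$ contains $f$ far pairs, then $|C|\delta_A(C)\le\eta|C|+f/(\theta|B|)$. Thus the sum of $|C|\delta_A(C)$ over all such classes is at most $2\eta|B|$. If these classes cover at least half of $B$, the second outcome holds. Otherwise the first holds, with $B'$ the union of the other classes. This proves \ref{sample}.\bbox

\section{Applying the bipartite lemma}

A blockade is {\em $\varepsilon$-pure} if for all distinct blocks $X,Y$, the number of edges between them is at most $\varepsilon|X||Y|$ or at least $(1-\varepsilon)|X||Y|$. A graph $H$ is {\em pure} if there exists $d\ge1$ such that for all sufficiently large integers $t$, every $H$-free graph $G$ with $|G|\ge t^d$ has a $(1/t)$-pure blockade of length $t$ and width at least $|G|/t^d$. Apart from minor changes this definition is from~\cite{nguyen}, where paths are shown to be pure. Here we show that all chains are.

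\begin{thm}\label{key}
Let $K\ge1$, and let $t$ be a sufficiently large integer, in terms of $K$. Let $(B_1,\ldots,B_t)$ be a blockade of width $W$ in a graph $G$. Then either
\begin{itemize}
\item $G$ has a $(1/t)$-pure blockade of length $t$ and width at least $W/t^K$; or
\item for some $i$ there are $A\subseteq\bigcup_{j\ne i}B_j$ and $B\subseteq B_i$, with $|A|\le t^4$ and $|B|\ge W/2$, such that every $A$-class of $B$ has size less than $W/t^K$.
\end{itemize}
\end{thm}
\Proof
We may assume that every block has size $W$. Let $A_i=\bigcup_{j\neq i}B_j$. Apply \ref{sample} to $A_i,B_i$ with $\eta=1/(8t^3)$, $\theta=t^{-K}$ and $s=t^4$; its hypothesis holds since $t$ is large. We may assume that the second outcome of \ref{sample} holds for every $i$. Let $D_i\subseteq B_i$ be a random block of the resulting blockade, chosen independently for each $i$.

Let $e_{ij}=\delta_{D_j}(D_i)$ for $i\ne j$. A uniformly random vertex of the random set $D_j$ takes each value in $B_j$ with probability at most $2/W$. Since $|A_i|<tW$, the expectation of $\sum_{j\ne i}e_{ij}$, given $D_i$, is at most $2t\,\delta_{A_i}(D_i)$. Hence the sum of all the $e_{ij}$ has expectation at most $8\eta t^2=1/t$. Fix $D_1,\ldots,D_t$ for which this sum is at most $1/t$.

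Let $i\neq j$, and let there be $p|D_i||D_j|$ edges between $D_i,D_j$. Choose $a,a'\in D_j$ and $b,b'\in D_i$ uniformly and independently. If exactly one of $ab,a'b'$ is an edge, then $a$ is mixed on $\{b,b'\}$ or $b'$ is mixed on $\{a,a'\}$. Consequently
$$\min(p,1-p)\le 2p(1-p)\le e_{ij}+e_{ji}\le 1/t,$$
and the first outcome holds. This proves \ref{key}.\bbox

\begin{thm}\label{descend}
Let $t$ be a sufficiently large integer, and let $(B_1,\ldots,B_t)$ be a blockade of width $W$ in $G$. Then $G$ has a blockade of length $t$ and width at least $W/t^{15}$ that either is $(1/t)$-pure, or lies in some $B_i$ and is $(\bigcup_{j\ne i}B_j)$-separated.
\end{thm}
\Proof
Apply \ref{key} with $K=10$. In its second outcome, the $A$-classes of $B$ have size less than $2t^{-10}|B|$. Then \ref{sperner}, with $s=t^4$ and $\theta=2t^{-10}$, gives an $A$-separated blockade in $B$ of length at least $t^2/8\ge t$ and width at least $W/(4t^{14})$. This proves \ref{descend}.\bbox

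A blockade {\em avoids} a chain $v_0,\ldots,v_k$ if there are no distinct blocks $X,Y$ and copy of the chain with $v_k$ in $X$ and $v_0,\ldots,v_{k-1}$ in $Y$.

\begin{thm}\label{avoid}
Let $t$ be a sufficiently large integer, and let $k\ge1$. If $G$ has a blockade of length $t$ and width $W$ that avoids a chain $v_0,\ldots,v_k$, then $G$ has a $(1/t)$-pure blockade of length $t$ and width at least $W/t^{15(k-1)}$.
\end{thm}
\Proof
We use induction on $k$. If $k=1$, the blockade is complete or anticomplete. Let $k\ge2$. By \ref{descend}, we may assume that some block includes a blockade $\mathcal C$ of length $t$ and width at least $W/t^{15}$, separated by the vertices of the other blocks.

Suppose that for some distinct blocks $X,Y$ of $\mathcal C$, there is a copy of $v_0,\ldots,v_{k-1}$ with $v_{k-1}$ in $X$ and the rest in $Y$. Among the separating vertices, one is complete to $X$ and anticomplete to $Y$, and another is anticomplete to $X$ and complete to $Y$. One of these two can serve as $v_k$, a contradiction. So $\mathcal C$ avoids $v_0,\ldots,v_{k-1}$, and the inductive hypothesis applies. This proves \ref{avoid}.\bbox

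If $H$ is a chain and $G$ is $H$-free with $|G|\ge t$, then any $t$ disjoint sets of size $\lfloor|G|/t\rfloor$ form a blockade avoiding $H$. Thus:

\begin{thm}\label{chainpure}
Every chain with at least two vertices is pure.
\end{thm}

\section{Sparsification}

The arguments of this section are by now standard, and come from~\cite{nss4}. A set $S\subseteq V(G)$ is {\em $y$-sparse} if each of its vertices has at most $y|S|$ neighbours in $S$, and {\em $y$-dense} if it is $y$-sparse in the complement. It is {\em $y$-restricted} if it is one or the other. We apply the same words to $G$ when $S=V(G)$. We need R\"odl's theorem~\cite{rodl}, in the form derived in \cite[4.3]{C5}:

\begin{thm}\label{rodl}
For every graph $H$ and $y>0$ there exists $\delta>0$ such that every $H$-free graph $G$ has a $y$-restricted set of size at least $\delta|G|$.
\end{thm}

We also need a theorem of Buci\'c, Fox and Pham~\cite{bfp}:

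\begin{thm}\label{viral}
If $F$ has the \EH{} property, there exists $d_0\ge1$ such that for all $\varepsilon\in(0,1/2)$, every graph $G$ with fewer than $(\varepsilon^{d_0}|G|)^{|F|}$ copies of $F$ has an $\varepsilon$-restricted set of size at least $\varepsilon^{d_0}|G|$.
\end{thm}

A non-null graph $G$ is {\em $(y,d)$-saturated} if it is $y$-restricted and all its $y^2$-restricted sets have size less than $y^d|G|$. Singletons are restricted, so this forces $|G|>y^{-d}$. Increasing $d$ strengthens the condition, and so \ref{sparse}, \ref{dense} and \ref{local} below remain true when $d$ is increased.

\begin{thm}\label{sparsify}
For every graph $H$, and all $y_0\in(0,1/2)$ and $d\ge1$, there exists $d'\ge1$ such that for all $x\in(0,y_0]$, every non-null $H$-free graph $G$ has either
\begin{itemize}
\item an $x$-restricted set of size at least $x^{d'}|G|$; or
\item a $(y,d)$-saturated induced subgraph with at least $y^{d'}|G|$ vertices, for some $y\in(x,y_0]$.
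\end{itemize}
\end{thm}
\Proof
Let $y_i=y_0^{2^i}$. For a constant $c\ge d$, say $i$ is {\em reached} if $G$ has a $y_i$-restricted set of size at least $y_i^c|G|$. By \ref{rodl} we can choose $c$, independent of $G$, so that $0$ is reached. Let $d'=2c$.

Choose $n$ minimum with $y_n\le x$; then $y_n\ge x^2$. If $n$ is reached, the first outcome holds. Otherwise some $i<n$ is reached, by a set $S$ say, while $i+1$ is not. Every $y_i^2$-restricted subset of $S$ has size less than $y_i^{2c}|G|\le y_i^d|S|$, so $G[S]$ satisfies the second outcome. This proves \ref{sparsify}.\bbox

Let $w$ be a vertex of a graph $F$. An {\em $(F,w)$-frame} in $B\subseteq V(G)$ is a pair $(R,D)$ of disjoint subsets of $B$, where $R$ is the image of a copy of $F\setminus w$ that extends to a copy of $F$ by mapping $w$ to any vertex of $D$.

\begin{thm}\label{frame}
If $F$ has the \EH{} property and $w\in V(F)$, the following holds for all sufficiently large constants $e$. If $0<y\le1/2$ and $G$ is $(y,d)$-saturated, then every $B\subseteq V(G)$ with $|B|\ge y^{d-e}|G|$ includes an $(F,w)$-frame $(R,D)$ with $|D|\ge y^e|B|$.
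\end{thm}
\Proof
Let $d_0$ be as in \ref{viral}, and let $e\ge 2d_0|F|$. Since $y^{2d_0}|B|\ge y^d|G|$, there is no $y^2$-restricted subset of $B$ of size at least $y^{2d_0}|B|$. By \ref{viral} there are at least $y^e|B|^{|F|}$ copies of $F$ in $G[B]$. Some copy of $F\setminus w$ extends to at least $y^e|B|$ of them. This proves \ref{frame}.\bbox

The next statement is immediate from the definition of a frame.

\begin{thm}\label{leaf}
Let $p$ be a leaf of $H$, with neighbour $p'$, and let $(R,D)$ be an $(H\setminus p,p')$-frame in an $H$-free graph. A vertex outside $R\cup D$ with no neighbour in $R$ has no neighbour in $D$.
\end{thm}

\begin{thm}\label{greedy}
Let $0<y\le1/16$ and $W>0$. Suppose that every $B\subseteq V(G)$ with $|B|\ge|G|/2$ includes a set $D$ with $|D|\ge W$ that is complete to a subset of $B$ of size at least $|B|-y^{1/2}|G|$. Then $G$ has a complete blockade of length at least $y^{-1/4}$ and width at least $W$. The same holds with ``anticomplete'' in place of ``complete''.
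\end{thm}
\Proof
Start with $B=V(G)$. Repeatedly take $D$ as the next block, and replace $B$ by the subset complete to $D$. After fewer than $y^{-1/4}$ steps we still have $|B|\ge(1-y^{1/4})|G|\ge|G|/2$, so we can continue. This proves \ref{greedy}.\bbox

\begin{thm}\label{sparse}
Let $p$ be a leaf of $H$, and suppose that $H\setminus p$ has the \EH{} property. There exists $d$ such that for all sufficiently small $y$, every $y$-sparse $(y,d)$-saturated $H$-free graph $G$ has an anticomplete blockade of length at least $y^{-1/4}$ and width at least $y^d|G|$.
\end{thm}
\Proof
Let $p'$ be the neighbour of $p$, let $e$ satisfy \ref{frame} for $(H\setminus p,p')$, and let $d=e+1$. Every $B\subseteq V(G)$ with $|B|\ge|G|/2$ includes an $(H\setminus p,p')$-frame $(R,D)$ with $|D|=\lceil y^{d}|G|\rceil\le y|G|$. At most $(2|H|+1)y|G|\le y^{1/2}|G|$ vertices belong to $R\cup D$ or have a neighbour in $R$. The other vertices of $B$ are anticomplete to $D$ by \ref{leaf}. Now apply \ref{greedy}. This proves \ref{sparse}.\bbox

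\section{Lifts}

The dense case is harder, and uses the following notions from~\cite{hzz}. A {\em lift} of a graph $F$ in $G$ consists of distinct vertices $z_i,b_i$ $(i\in V(F))$ of $G$, such that for all distinct $i,j\in V(F)$:
\begin{itemize}
\item if $ij\in E(F)$, then $z_i$ is adjacent to both $z_j$ and $b_j$; and
\item if $ij\notin E(F)$, then $\{z_i,b_i\}$ is anticomplete to $\{z_j,b_j\}$.
\end{itemize}
Thus a pair with distinct indices behaves as in $F$, except that an edge $b_ib_j$ may be missing. An {\em $r$-arm} is an induced path $z_{i_1},b_{i_2},\ldots,b_{i_r}$ with $i_1,\ldots,i_r$ distinct.

The next result was proved in~\cite{hzz} when $H$ is a path. We follow that proof, except that a greedy choice replaces its Ramsey argument.

\begin{thm}\label{arms}
Let $q_0,\ldots,q_n$ be an induced path of $H$, such that no vertex outside the path is mixed on $\{q_1,\ldots,q_n\}$. Suppose that $H\setminus q_n$ has the \EH{} property. Then for $1\le r\le n$ there is a graph $F_r$ with the \EH{} property, such that every lift of $F_r$ in an $H$-free graph contains an $r$-arm.
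\end{thm}
\Proof
We may take $F_1=K_1$ and $F_2=K_2$. Suppose that $2\le r\le n-1$ and $F_r$ exists. Let $F_{r+1}$ be obtained from $H\setminus q_n$ by substituting a copy of $F_r$, with vertex set $S_j$, for $q_j$, for each $j$ with $1\le j\le n-1$. Let $S_0=\{q_0\}$. By \ref{aps}, $F_{r+1}$ has the \EH{} property. Take a lift of it in an $H$-free graph.

\step{1}{If $n-r\le j\le n-2$ and $i\in S_j$, then $b_i$ is adjacent to $b_{i'}$ for some $i'\in S_{j+1}$.}

Suppose not. There is an $r$-arm with indices in $S_{j+1}$. Since $n-j\le r$, we may map $q_{j+1},\ldots,q_n$ to its first $n-j$ vertices. Map $q_j$ to $b_i$; this is adjacent to the first vertex of the arm and to no other. Map each of $q_0,\ldots,q_{j-1}$ to a $z$-vertex with index in the corresponding set $S_0,\ldots,S_{j-1}$, and map each vertex $h$ of $H$ outside the path to $z_h$.

Every pair not yet considered involves one of these last $z$-vertices, so its adjacency is given by $F_{r+1}$. No vertex of $H$ outside $\{q_j,\ldots,q_n\}$ is mixed on $\{q_{j+1},\ldots,q_n\}$, since $j\ge1$. So we have a copy of $H$, a contradiction. This proves (1).

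\medskip
By (1) there is a path of $b$-vertices with one index in each of $S_{n-r},\ldots,S_{n-1}$, in order. Precede it by a $z$-vertex with index in $S_{n-r-1}$. Non-consecutive sets $S_j$ are anticomplete in $F_{r+1}$, so this is an $(r+1)$-arm. This proves \ref{arms}.\bbox

Let us say $H$ is {\em hinged} if it is obtained from a graph $J$ by attaching a pendant path $p_1,\ldots,p_\ell$ at a hinge $u$, where $H\setminus p_\ell$ has the \EH{} property, and in case (H2) so does $H\setminus q_m$.

\begin{thm}\label{force}
If $H$ is hinged, there is a graph $F$ with the \EH{} property such that no $H$-free graph contains a lift of $F$ together with a further vertex adjacent to every $z_i$ and to no $b_i$.
\end{thm}
\Proof
Let $n=\ell$ in case (H1), and $n=\max(\ell,m)$ in case (H2). Apply \ref{arms} to $u,p_1,\ldots,p_\ell$ or to $u,q_1,\ldots,q_m$, using a path of length $n$. We obtain a graph $T$ with the \EH{} property, every lift of which in an $H$-free graph contains an $n$-arm.

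In case (H1) let $J'=J\setminus u$. In case (H2) let $J'$ be obtained from $J\setminus\{u,q_2,\ldots,q_m\}$ by substituting $T$ for $q_1$. Let $F$ be the disjoint union of $J'$ and another copy of $T$. By \ref{aps}, $F$ has the \EH{} property.

Suppose that an $H$-free graph contains a lift of $F$ and a vertex $v$ as described. Map $u$ to $v$, and map $p_1,\ldots,p_\ell$ to an $\ell$-arm with indices in the second copy of $T$. In case (H1), map each neighbour $h$ of $u$ in $J$ to $z_h$, and map its non-neighbour $w$, if there is one, to $b_w$. In case (H2), map $q_1,\ldots,q_m$ to an $m$-arm with indices in the copy of $T$ in $J'$, and map each other vertex $h$ of $J\setminus u$ to $z_h$. In both cases this is a copy of $H$, a contradiction. This proves \ref{force}.\bbox

\section{Excluding a chain}

We can now handle the dense case. The use of a leaf to make sparse pairs of blocks anticomplete, in (1) below, is as in~\cite{nguyen}, and the final counting is as in~\cite{nss7,hjz}.

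\begin{thm}\label{dense}
Let $H$ be hinged and pure. There exists $d$ such that for all sufficiently small $y$, every $y$-dense $(y,d)$-saturated $H$-free graph $G$ has a complete blockade of length at least $y^{-1/4}$ and width at least $y^d|G|$.
\end{thm}
\Proof
Let $F$ satisfy \ref{force}, and choose $\sigma>0$ such that every non-null $F$-free graph on $n$ vertices has a clique or stable set of size at least $n^\sigma$. Let $p=p_\ell$, with neighbour $p'$, and let $e$ satisfy \ref{frame} for $(H\setminus p,p')$. Let $d_1$ be the constant in the definition of purity. Define
$$N=\lceil y^{-1-3/\sigma}\rceil,\qquad \beta=\frac{y^{e+3}}{4N|H|},\qquad t=\lceil 2N^3/\beta\rceil.$$
There is a constant $c$ with $t\le y^{-c}$ for all small $y$. Let $d=cd_1+e+2$.

Let $B\subseteq V(G)$ with $|B|\ge|G|/2$. By \ref{greedy}, it suffices to find $D\subseteq B$ with $|D|\ge y^d|G|$ such that all but at most $4y|G|$ vertices of $G$ are complete to $D$.

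\step{1}{There is a blockade $(D_1,\ldots,D_N)$ in $B$, with all blocks of the same size $W'$, where $y^d|G|\le W'\le y|G|/N$, and a graph $Q$ on $\{1,\ldots,N\}$, such that for all distinct $i,j$:
\begin{itemize}
\item if $ij\notin E(Q)$, then $D_i$ is anticomplete to $D_j$; and
\item if $ij\in E(Q)$, then every vertex of $D_i$ has at most $y^3W'$ non-neighbours in $D_j$.
\end{itemize}}

Since $|G|>y^{-d}$, we have $|B|\ge t^{d_1}$. So there is a $(1/t)$-pure blockade in $B$ of length $t$ and width at least $W=\lceil|B|/t^{d_1}\rceil$. Keep $N$ of its blocks, and let $Q$ record which pairs of them are dense. Call a pair of vertices in different blocks {\em wrong} if its adjacency disagrees with $Q$. By taking random subsets of the blocks, we obtain $B_1,\ldots,B_N$, each of size $W$, with at most $N^2W^2/t\le\beta W^2/(2N)$ wrong pairs altogether.

Delete from $B_i$ every vertex that forms wrong pairs with more than $\beta W$ vertices of some $B_j$. At least $W/2\ge y^{d-e}|G|$ vertices remain. By \ref{frame} they include an $(H\setminus p,p')$-frame $(R_i,D_i')$ with $|D_i'|\ge y^eW/2$.

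Next, delete from each $D_j'$ the vertices with a neighbour in some $R_i$, where $i\ne j$ and $ij\notin E(Q)$. This removes at most $N|H|\beta W\le y^eW/4$ vertices. Choose $D_j$ among the rest, with size $W'=\lceil y^eW/4\rceil$. The first bullet holds by \ref{leaf}, and the second holds since $\beta W\le y^3W'$. Finally $y^d|G|\le W'\le W\le 2|G|/t\le y|G|/N$. This proves (1).

\step{2}{If $I\subseteq V(Q)$ and $|I|\ge yN$, then $Q[I]$ contains a copy of $F$.}

Otherwise $Q$ has a clique or stable set of size at least $(yN)^\sigma\ge y^{-3}$. The union of the corresponding blocks is $2y^3$-restricted, and hence $y^2$-restricted. It has size at least $y^d|G|$, contrary to saturation. This proves (2).

\medskip
For $v\notin D_1\cup\cdots\cup D_N$, let $I(v)$ be the set of $i$ such that $v$ has a non-neighbour in $D_i$ and at least $W'/2$ neighbours in $D_i$.

\step{3}{$|I(v)|<yN$ for every such $v$.}

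Suppose not. By (2) we may regard $F$ as an induced subgraph of $Q[I(v)]$. For each $i\in V(F)$, choose $b_i\in D_i$ nonadjacent to $v$. Then choose $z_i\in D_i$ for each $i\in V(F)$ in turn. We require $z_i$ to be adjacent to $v$, and for every neighbour $j$ of $i$ in $F$, to be adjacent to $b_j$, and to $z_j$ if that has already been chosen. This is possible since $2|F|y^3W'<W'/2$. We obtain a lift of $F$, which with $v$ contradicts \ref{force}. This proves (3).

\medskip
By (3) and averaging, there exists $i$ that belongs to $I(v)$ for at most $y|G|$ vertices $v$. Since $G$ is $y$-dense, at most $2y|G|$ vertices have more than $W'/2$ non-neighbours in $D_i$. At most $y|G|$ vertices lie in $D_1\cup\cdots\cup D_N$. All other vertices are complete to $D_i$. This proves \ref{dense}.\bbox

\begin{thm}\label{criterion}
Every pure hinged graph has the \EH{} property.
\end{thm}
\Proof
Let $H$ be pure and hinged. Choose $d\ge1$ and $y_0\in(0,1/2)$ such that \ref{sparse} and \ref{dense} hold for all $y\le y_0$, and let $d'$ be as in \ref{sparsify}. Choose $\tau>0$ with $\tau\le1/(4(d+d'))$ and $2^{-1/(2d'\tau)}\le y_0$.

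As in~\cite{C5}, let $\kappa(G)=\alpha(G)\omega(G)$, the product of the sizes of a largest stable set and a largest clique. It suffices to show that $\kappa(G)\ge|G|^\tau$ for every non-null $H$-free graph $G$. Let $G$ be a smallest counterexample. Then $|G|\ge2$, so $|G|^\tau>\kappa(G)\ge2$. Hence $x=|G|^{-1/(2d')}\le y_0$, and we may apply \ref{sparsify}.

Suppose first that there is an $x$-restricted set $S$ with $|S|\ge x^{d'}|G|\ge1/x$. Then $S$ includes a clique or stable set of size at least
$$\frac{|S|}{x|S|+1}\ge\frac1{2x}\ge\frac{|G|^{2\tau}}2\ge|G|^\tau,$$
a contradiction. So for some $y\le y_0$ there is a $(y,d)$-saturated induced subgraph with at least $y^{d'}|G|$ vertices. By \ref{sparse} or \ref{dense}, $G$ has a complete or anticomplete blockade $(B_1,\ldots,B_k)$ with $k\ge y^{-1/4}$ and width at least $y^{d+d'}|G|$. Either the clique numbers or the stability numbers of the blocks add, and so by the minimality of $G$,
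$$\kappa(G)\ge\sum_{1\le i\le k}\kappa(G[B_i])\ge y^{-1/4}\,(y^{d+d'}|G|)^\tau\ge|G|^\tau,$$
again a contradiction. This proves \ref{criterion}.\bbox

We deduce \ref{chainthm}, which we restate:

\begin{thm}\label{chainthm2}
Every chain has the \EH{} property.
\end{thm}
\Proof
Let $H$ be a chain $v_0,\ldots,v_k$. We use induction on $k$, and may assume $k\ge2$. The complement of a chain is a chain, so we may assume that $v_{k-1}$ is the only neighbour of $v_k$.

Choose $j\ge1$ maximum such that either $j=1$, or $v_{j-1}$ is the only non-neighbour of $v_j$ among $v_0,\ldots,v_{j-1}$. Then $j<k$. The vertex $v_j$ satisfies (H1) in $H[\{v_0,\ldots,v_j\}]$, and $v_{j+1},\ldots,v_k$ is a pendant path attached at $v_j$. By the inductive hypothesis $H\setminus v_k$ has the \EH{} property, so $H$ is hinged. It is pure by \ref{chainpure}, and \ref{criterion} applies. This proves \ref{chainthm2}.\bbox

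\section{Attaching a pendant path}

To prove \ref{hingethm} we must show that hinged graphs are pure, although they need not be chains. We will find a blockade that avoids a path, and then use \ref{avoid}.

Until the end of the proof of \ref{hingepure}, fix a hinged graph $H$, with $J,u,p_1,\ldots,p_\ell$ as before, such that $u$ has a non-neighbour in $J$. Let $p=p_\ell$, with neighbour $p'$. In case (H1), let $F=J\setminus u$, let $w$ be the non-neighbour of $u$, and let $m=2$. In case (H2), let $F=J\setminus\{u,q_2,\ldots,q_m\}$ and $w=q_1$. Since $F$ is an induced subgraph of $H\setminus p$, it has the \EH{} property.

Let $v$ be a vertex and $D$ a set of vertices not containing $v$.
\begin{itemize}
\item $v$ is {\em long} on $D$ if there is an induced path of length $m$, starting at $v$, whose other vertices belong to $D$.
\item A blockade is {\em short} if no vertex in one block is long on another block; that is, it avoids the path of length $m$.
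\item A {\em $j$-tail of $v$ off $D$} is an induced path of length $j$, starting at $v$, whose other vertices lie outside $D$ and have no neighbours in $D$.
\end{itemize}
We will use the following observation twice.

\begin{thm}\label{tails}
If every vertex of $A$ has a $j$-tail off $B$, and $X,Y$ are distinct blocks of an $A$-separated blockade in $B$, then every vertex of $X$ has a $(j+1)$-tail off $Y$.
\end{thm}
\Proof
Step to a vertex of $A$ that is complete to $X$ and anticomplete to $Y$, and then follow its tail. This proves \ref{tails}.\bbox

\begin{thm}\label{notlong}
Let $(R,D)$ be an $(F,w)$-frame in a set $B$ of vertices of an $H$-free graph. If $v\notin B$ has an $\ell$-tail off $B$ and is complete to $R$, then $v$ is not long on $D$.
\end{thm}
\Proof
Suppose that $v$ is long on $D$. In case (H1), $v$ has a non-neighbour in $D$, which can serve as $w$. In case (H2), the path from $v$ into $D$ supplies $q_1,\ldots,q_m$. With $R$ this gives a copy of $J$ in which $v$ plays the part of $u$, and the tail extends it to a copy of $H$. This proves \ref{notlong}.\bbox

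The main step is the next result. If most outside vertices are nearly complete or nearly anticomplete to some large set, we can stop most of them from being long. If not, they separate a blockade whose blocks are dense to each other, and this can be made short.

\begin{thm}\label{local}
There exists $d$ such that the following holds for all sufficiently small $y$. Let $G$ be $H$-free, and let $A,S\subseteq V(G)$ be disjoint and nonempty. Suppose that $G[S]$ is $(y,d)$-saturated, and every vertex of $A$ has an $\ell$-tail off $S$. Then either
\begin{itemize}
\item there is a short blockade in $S$ of length at least $y^{-1/64}$ and width at least $y^d|S|$; or
\item there exists $D\subseteq S$ with $|D|\ge y^d|S|$, on which at most $y^{1/64}|A|$ vertices of $A$ are long.
\end{itemize}
\end{thm}
\Proof
Let $e\ge1$ satisfy \ref{frame} for both $(H\setminus p,p')$ and $(F,w)$, and let $d\ge2e+4$ satisfy \ref{sparse}. Anticomplete blockades are short, so by \ref{sparse} we may assume that $S$ is $y$-dense. Let $\eta=y^{1/32}$ and $s=\lceil y^{-1/16}\rceil$. Since $y$ is small, we may apply \ref{sample} to $A,S$ with $\theta=y$.

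\step{1}{We may assume that the first outcome of \ref{sample} holds.}

Otherwise there exists $C\subseteq S$ with $|C|\ge y|S|$ and $\delta_A(C)\le4\eta$. Call $a\in A$ {\em high} if it is adjacent to at least half of $C$, and {\em low} otherwise. Call $(a,b)\in A\times C$ {\em exceptional} if $a$ is high and nonadjacent to $b$, or low and adjacent to $b$. A vertex $a$ with $\rho|C|$ neighbours in $C$ is in $\min(\rho,1-\rho)|C|\le2\rho(1-\rho)|C|$ exceptional pairs. So there are at most $\delta_A(C)|A||C|\le4\eta|A||C|$ exceptional pairs. Hence the set $C'$ of vertices of $C$ in at most $8\eta|A|$ exceptional pairs has size at least $|C|/2\ge y^2|S|$.

By \ref{frame} there is an $(H\setminus p,p')$-frame $(R_1,D_1)$ in $C'$, and an $(F,w)$-frame $(R_2,D_2)$ in $D_1$, with $|D_2|\ge y^{2e+2}|S|$. At most $16|H|\eta|A|\le y^{1/64}|A|$ vertices of $A$ form an exceptional pair with a vertex of $R_1\cup R_2$. Let $a$ be any other vertex of $A$. If $a$ is low, it is anticomplete to $R_1$, and hence to $D_2$ by \ref{leaf}. If $a$ is high, it is complete to $R_2$, and \ref{notlong} applies. In neither case is $a$ long on $D_2$, so the second bullet holds. This proves (1).

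\medskip
Thus there are $A'\subseteq A$ and $S'\subseteq S$, with $|A'|\le s$ and $|S'|\ge|S|/2$, such that the $A'$-classes of $S'$ have size less than $2y|S'|$. By \ref{sperner} there is an $A$-separated blockade $\mathcal X$ in $S$ whose blocks have size between $y^2|S|$ and $2y|S|$, and whose union $U$ satisfies
$$|U|\ge |S|/(8s^2)\ge y^{1/4}|S|.$$

Let $k=\lceil y^{-1/8}\rceil$. For $i=1,\ldots,k$ in turn we choose a block $X_i$ of $\mathcal X$, and an $(F,w)$-frame $(R_i,D_i)$ in $X_i$ with $|D_i|\ge y^{e+3}|S|$, as follows. Say a vertex of $U$ is {\em spoiled by $i$} if it belongs to $X_i$, or has a non-neighbour in $R_i$, or has more than $y^{1/2}|D_i|$ non-neighbours in $D_i$. Since $S$ is $y$-dense, each $i$ spoils at most
$$(2y+|H|y+y^{1/2})|S|\le2y^{1/2}|S|$$
vertices. So at every stage at most $4y^{3/8}|S|<|U|/2$ vertices are spoiled. Choose the next block so that at least half of it is unspoiled, and use \ref{frame} to choose the next frame within its unspoiled part.

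If $i<j$, then $D_j$ is complete to $R_i$, and every vertex of $R_j$ has at most $y^{1/2}|D_i|$ non-neighbours in $D_i$. Let $D_i'$ be the set of vertices of $D_i$ that are complete to $R_j$ for all $j>i$. Then
$$|D_i'|\ge(1-k|H|y^{1/2})|D_i|\ge y^{e+4}|S|.$$
For all distinct $i,j$, every vertex of $D_j'$ is complete to $R_i$, and has an $\ell$-tail off $X_i$ by \ref{tails}. By \ref{notlong} it is not long on $D_i'$. So $(D_1',\ldots,D_k')$ is short, and the first bullet holds. This proves \ref{local}.\bbox

We iterate this by a variant of the ``layout'' argument of~\cite{nss7}, using a weight function that rewards either outcome.

\begin{thm}\label{iterate}
There exists $L\ge1$ such that the following holds for all sufficiently large integers $t$. Let $G$ be $H$-free, and let $A,B\subseteq V(G)$ be disjoint, with $|A|\le t^4$ and $B\ne\emptyset$. Suppose that every vertex of $A$ has an $\ell$-tail off $B$. Then $B$ includes either
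\begin{itemize}
\item a $t^{-3}$-restricted set of size at least $|B|/t^L$; or
\item a short blockade of length at least $t$ and width at least $|B|/t^L$; or
\item a set of size at least $|B|/t^L$ on which no vertex of $A$ is long.
\end{itemize}
\end{thm}
\Proof
Choose $d\ge1$ and $y_0\in(0,1/2)$ such that \ref{local} holds for all $y\le y_0$, and let $d'$ be as in \ref{sparsify}. Let
$$\gamma=\frac1{64(d+d')},\qquad L=3(d+d')+\frac5\gamma,$$
and let $t^{-3}\le y_0$. Suppose that all three outcomes fail. For $D\subseteq B$ with $|D|\ge|B|/t^L$, let $\mu(D)$ be the number of vertices of $A$ that are long on $D$. Then $1\le\mu(D)\le t^4$, and $\mu$ does not increase on passing to subsets. Define $f(D)=|D|^\gamma/\mu(D)$.

Call a blockade in $B$ {\em admissible} if it is short, has width at least $|B|/t^L$, and the sum of $f$ over its blocks is at least $|B|^\gamma/t^4$. The blockade $(B)$ is admissible. Choose an admissible blockade of maximum length, and subject to that with the sum of $\mu$ over its blocks minimum. Its length is less than $t$, so some block $D$ has $f(D)\ge|B|^\gamma/t^5$. Hence $|D|\ge t^{-5/\gamma}|B|$.

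Apply \ref{sparsify} to $G[D]$ with $x=t^{-3}$. Since the first bullet fails, there exist $y\in(t^{-3},y_0]$ and $S\subseteq D$ with $|S|\ge y^{d'}|D|$, such that $G[S]$ is $(y,d)$-saturated. Apply \ref{local} to $S$ and the set of vertices of $A$ that are long on $D$. Each set $D'$ that it provides satisfies
$$|D'|\ge y^{d+d'}|D|\ge|B|/t^L,\qquad\text{and so}\qquad|D'|^\gamma\ge y^{1/64}|D|^\gamma.$$

In the first outcome of \ref{local}, replace $D$ by the at least $y^{-1/64}$ blocks of the short blockade. Their $f$-values sum to at least $f(D)$, so we obtain a longer admissible blockade. In the second outcome, replace $D$ by the single set $D'$, which has $\mu(D')\le y^{1/64}\mu(D)$. Then $f(D')\ge f(D)$, so we obtain an admissible blockade of the same length with a smaller sum of $\mu$. Each is a contradiction. This proves \ref{iterate}.\bbox

\begin{thm}\label{hingepure}
$H$ is pure.
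\end{thm}
\Proof
Let $L$ satisfy \ref{iterate}, and let $d=L+15(\ell+m)+20$. Let $t$ be a large integer, and let $G$ be $H$-free with $|G|\ge t^d$. We seek a $(1/t)$-pure blockade of length $t$ and width at least $|G|/t^d$.

Start with any blockade of length $t$ and width at least $|G|/t^2$, and apply \ref{descend} $\ell$ times in succession. If a $(1/t)$-pure blockade appears, we are done. Otherwise, by \ref{tails}, we obtain a blockade of length $t$ and width $W\ge|G|/t^{15\ell+2}$ in which every vertex of each block has an $\ell$-tail off each other block.

Apply \ref{key} to it with $K=L+10$. We may assume the second outcome, with sets $A,B$. Thus $|A|\le t^4$, $|B|\ge W/2$, every vertex of $A$ has an $\ell$-tail off $B$, and the $A$-classes of $B$ have size less than $W/t^{L+10}$. Now apply \ref{iterate}.

Suppose that there is a $t^{-3}$-restricted set $S$ with $|S|\ge|B|/t^L$. Then $|S|\ge t$, and any $t$ disjoint subsets of $S$ of size $\lfloor|S|/t\rfloor$ form a $(1/t)$-pure blockade of the required width.

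Suppose instead that no vertex of $A$ is long on some $D\subseteq B$ with $|D|\ge|B|/t^L$. The $A$-classes of $D$ have size less than $2t^{-10}|D|$. By \ref{sperner} there is an $A$-separated blockade in $D$ of length at least $t$ and width at least $|D|/t^{15}$. It is short. For if a vertex of a block $X$ is long on another block $Y$, then a vertex of $A$ that is complete to $X$ and anticomplete to $Y$ is long on $D$.

So in this case, and also in the remaining outcome of \ref{iterate}, there is a short blockade of length $t$ and width at least $|B|/t^{L+15}$. By \ref{avoid}, there is a $(1/t)$-pure blockade of length $t$ and width at least $|B|/t^{L+15m}\ge|G|/t^d$. This proves \ref{hingepure}.\bbox

Now we can prove \ref{hingethm}, which we restate:

\begin{thm}\label{hingethm2}
If $J$ has the \EH{} property, and $H$ is obtained from $J$ by attaching a pendant path at a hinge $u$, then $H$ has the \EH{} property.
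\end{thm}
\Proof
We use induction on $|H|$. If $u$ has no non-neighbour in $J$, then $H$ is a path, or is obtained by substituting $J\setminus u$ for an end of a path, and the result follows from \ref{chainthm2} and \ref{aps}. So we assume that $u$ has a non-neighbour in $J$.

The graph $H\setminus p_\ell$ has the \EH{} property, since it either equals $J$ or satisfies the inductive hypothesis. In case (H2), $u$ is also a hinge of $J\setminus q_m$, so $H\setminus q_m$ has the property too. Thus $H$ is hinged. It is pure by \ref{hingepure}, and \ref{criterion} applies. This proves \ref{hingethm2}.\bbox

Finally, let $J$ be a path of length $b+1$, and let $u$ be the neighbour of one of its ends. Then $u$ is a hinge of $J$, by (H1) if $b=1$ and by (H2) otherwise. The path $J$ has the \EH{} property by \ref{chainthm2}, and attaching a pendant path of length $c$ at $u$ gives $S_{1,b,c}$. So \ref{clawthm} follows from \ref{hingethm2}.

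\begin{thebibliography}{99}

\bibitem{aps} N. Alon, J. Pach and J. Solymosi, ``Ramsey-type theorems with forbidden subgraphs'', {\em Combinatorica} 21 (2001), 155--170.

\bibitem{bfp} M. Buci\'c, J. Fox and H. T. Pham, ``Equivalence between Erd\H{o}s-Hajnal and polynomial R\"odl and Nikiforov conjectures'', arXiv:2403.08303.

\bibitem{ckos} M. Chudnovsky, R. Kim, S. Oum and P. Seymour, ``Unavoidable induced subgraphs in large graphs with no homogeneous sets'', {\em J. Combin. Theory Ser. B} 118 (2016), 1--12.

\bibitem{safra} M. Chudnovsky and S. Safra, ``The Erd\H{o}s-Hajnal conjecture for bull-free graphs'', {\em J. Combin. Theory Ser. B} 98 (2008), 1301--1310.

\bibitem{C5} M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, ``Erd\H{o}s-Hajnal for graphs with no 5-hole'', {\em Proc. London Math. Soc.} 126 (2023), 997--1014.

\bibitem{E} P. Erd\H{o}s, ``Some remarks on the theory of graphs'', {\em Bull. Amer. Math. Soc.} 53 (1947), 292--294.

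\bibitem{EH} P. Erd\H{o}s and A. Hajnal, ``Ramsey-type theorems'', {\em Discrete Applied Math.} 25 (1989), 37--52.

\bibitem{ESz} P. Erd\H{o}s and G. Szekeres, ``A combinatorial problem in geometry'', {\em Compositio Math.} 2 (1935), 463--470.

\bibitem{fps} J. Fox, J. Pach and A. Suk, ``Erd\H{o}s-Hajnal conjecture for graphs with bounded VC-dimension'', {\em Discrete Comput. Geom.} 61 (2019), 809--829.

\bibitem{gyarfas} A. Gy\'arf\'as, ``Problems from the world surrounding perfect graphs'', {\em Zastos. Mat.} 19 (1987), 413--441.

\bibitem{hjz} S. Huang, Y. Ju and Y. Zhou, ``Erd\H{o}s-Hajnal conjecture beyond five-vertex graphs'', arXiv:2606.06258.

\bibitem{hzz} S. Huang, Y. Zhou and Y. Zhou, ``The Erd\H{o}s-Hajnal property for paths'', arXiv:2611.01963.

\bibitem{ls} L. Lov\'asz and B. Szegedy, ``Regularity partitions and the topology of graphons'', in {\em An Irregular Mind}, Bolyai Soc. Math. Stud. 21 (2010), 415--446.

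\bibitem{nguyen} T. H. Nguyen, ``Erd\H{o}s-Hajnal for excluding paths'', arXiv:2610.24887.

\bibitem{nss4} T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. IV. New graphs with the Erd\H{o}s-Hajnal property'', arXiv:2307.06455.

\bibitem{nss7} T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. VII. The five-vertex path'', {\em Proc. London Math. Soc.} 132 (2026), e70133.

\bibitem{rodl} V. R\"odl, ``On universality of graphs with uniformly distributed edges'', {\em Discrete Math.} 59 (1986), 125--134.

\bibitem{tn} V.-H. Tran and T. M. Nguyen, ``The Erd\H{o}s-Hajnal property for the six-vertex graph with edge set $\{ab,bc,cd,de,af,bf,df\}$'', arXiv:2608.28551.

\end{thebibliography}
\end{document}
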